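\documentclass[a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the $8\pi$ Bound for Conformally Constrained Willmore Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every conformal class of tori contains an embedding into $\R^5$ with Willmore
energy less than $8\pi$, and therefore a smooth embedded minimizer in $\R^n$ for
each $n\geq 5$. In $\R^3$ and $\R^4$ the bound fails on open sets of conformal classes.
\end{abstract}

\section*{Introduction}
The Willmore energy of a closed immersed surface $f:\Sigma\to\R^n$ with mean
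curvature vector $\vec H$ is
$$
\W(f)=\frac14\int_\Sigma|\vec H|^2\,d\mu .
$$
It is M\"obius invariant, and for surfaces in $\Ss^n$ it becomes
$\int(\frac14|\vec H|^2+1)\,d\mu$. For $\tau=a+ib$ with $b>0$ put
$\Sigma_\tau=\C/(\Z+\tau\Z)$ and
$$
\M_n(\tau)=\inf\{\W(f)\,:\,f:\Sigma_\tau\to\R^n\mbox{ a smooth conformal immersion}\}.
$$
Up to orientation, each conformal class has a representative with
$0\leq a\leq\frac12$ and $|\tau|\geq1$. The existence theory for this problem rests
on the condition
\begin{equation}\label{bound}
\M_n(\tau)<8\pi .
\end{equation}
If (\ref{bound}) holds, then there is a minimizer among $W^{2,2}$ conformal
immersions \cite{KL,Ri}, which is smooth \cite{KS} and embedded \cite{LY}.
The condition is known for rectangular classes, see \cite{HP,DMSS}. It is delicate
for long tori, because $\liminf_{b\to\infty}\M_n(a+ib)\geq8\pi$ by \cite{KL}.
Lamm and Sch\"atzle \cite{LS} ask whether the infimum is attained in every class
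of tori. They prove $\M_n(\tau)\leq8\pi$ for all $\tau$ and $n\geq4$, using
immersions whose energies tend to $8\pi$ from above. They also show that
$\M_3(\tau)$ is attained whenever $\M_3(\tau)\leq8\pi$.

We determine the dimensions in which (\ref{bound}) holds for all conformal classes.

\begin{thm}\label{main}
The inequality $\M_n(\tau)<8\pi$ holds for all $\tau$ if and only if $n\geq5$.
More precisely:
\begin{itemize}
\item[(i)] For $n\geq5$ and every $\tau$ we have $\M_n(\tau)<8\pi$, and the infimum
is attained by a smooth embedding.
\item[(ii)] If $\frac14<a\leq\frac12$ and $b$ is large, then $\M_4(\tau)<8\pi$.
If $0<a<\frac14$ and $b$ is large, then $\M_4(\tau)=8\pi$ and the infimum is not attained.
\item[(iii)] If $0<a\leq\frac12$ and $b$ is large, then $\M_3(\tau)>8\pi$.
\end{itemize}
The lower bound required for $b$ is uniform for $a$ in compact subsets of the
stated intervals.
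\end{thm}

The method starts from the stability analysis of Kuwert and Lorenz \cite{KLo}.
They subtract a Lagrange multiplier term from the second variation, split the
resulting form by the characters of a symmetry group, and turn negative directions
into variations of exactly the prescribed conformal type. We carry this out at the
branched double cover of the sphere, where the symmetry group is $\Z_2\times\Z_2$.
Here the conformal class can be corrected at no cost, and the effective constraint
is a degenerate quadratic one at the branch points. The lower bounds come from a
Fourier decomposition of the second variation on the two nearly spherical pieces of
a long torus. The two computations are independent, and both produce the factor
$\cos2\pi a$ behind (ii). The borderline $a=\frac14$ in $\R^4$ is not decided here.

The idea of perturbing the double cover and restoring the conformal class by a
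surjectivity argument is due to Lamm and Sch\"atzle \cite{LS}. Our test fields are
modelled on the Jacobi fields of Montiel and Ros \cite{MR}. The function $Z$ and the
disk $\Dd$ of Section 2 are familiar from the study of the Green function of a torus
\cite{LW}. For $n=3$, a qualitative description of degenerating surfaces by spheres
and catenoids was given by Scharrer, Schlierf and West \cite{SSW}. Statement (iii)
confirms, for long tori, a numerical observation reported by Heller and Pedit \cite{HP}.

\section{Definitions}
We write $x\cdot y$ for the complex bilinear product on $\C^n$ and $|x|$ for the
Hermitian norm. A vector is null if $x\cdot x=0$.

\begin{dfi}[Double cover]
A double cover is a branched conformal map $N:\Sigma\to\Ss^2$ of degree two defined
on a torus. The measure and the Laplacian of the pullback metric are denoted by
$\mu_N$ and $\Delta_N$.
\end{dfi}

There are four branch points. In a flat coordinate $z$ centered at one of them, $N$ is
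even and $N=N(0)+\Re(ez^2)+O(|z|^4)$ with a null vector $e\neq0$.

\begin{dfi}[Admissible field]
Let $\phi\in C^\infty(\Sigma,\R^m)$ have an expansion $\phi=\Re(cz)+O(|z|^3)$ at each
branch point. We put
$$
Q(\phi)=\int_\Sigma\Delta_N\phi\cdot(\Delta_N\phi+2\phi)\,d\mu_N ,
$$
and call $\phi$ admissible if the four vectors $c\in\C^m$ are null and nonzero.
\end{dfi}

In the next lemma, tori of different classes are identified by real linear maps.

\begin{lem}\label{lemperturb}
For $\tau$ near $\tau_0$, let $N_\tau$ be a double cover on a torus of class $\tau$
and $\phi_\tau$ an admissible field with values in $\R^m$, both depending
continuously on $\tau$ in $C^\infty$. If $Q(\phi_{\tau_0})<0$, then
$\M_{m+2}(\tau_0)<8\pi$.
\end{lem}

\begin{proof}
All estimates will be locally uniform in $\tau$. Consider
$$
f_\varepsilon=\frac{(N,\varepsilon\phi)}{\sqrt{1+\varepsilon^2|\phi|^2}}:\Sigma\to\Ss^{m+2}.
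$$
Near a branch point write $f_\varepsilon=(N(0),0)+X+R$ with
$X=\Re(ez^2,\varepsilon cz)$. As $e$ and $c$ are null, $X$ is a conformal minimal
immersion, whose metric $\lambda^2|dz|^2$ has $\lambda^2$ comparable to
$|z|^2+\varepsilon^2$. Taylor's formula gives $|\nabla^kR|\leq C\lambda^2|z|^{2-k}$ for
$k\leq2$. The metric of $f_\varepsilon$ is therefore
$g_{ij}=\lambda^2(\delta_{ij}+O(\lambda|z|))$. Hence $f_\varepsilon$ is an immersion for
small $\varepsilon>0$, and its conformal structure converges uniformly on $\Sigma$ to
the given one.

We claim that the mean curvature in the sphere satisfies
$|\vec H_\varepsilon|\leq C\varepsilon/\lambda$. For $|z|\leq\varepsilon$ this follows from
$|g^{ij}\partial^2_{ij}f_\varepsilon|\leq C\lambda^{-2}(\lambda|z|+\lambda^2)\leq C$.
For $|z|=r\geq\varepsilon$ put $z=ry$ and $\varepsilon=rt$. Then
$$
r^{-2}\big(f_{rt}(ry)-(N(0),0)\big)=\Re(ey^2,tcy)+r^2S(r,t,y),
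$$
where $S$ is smooth for small $r\geq0$, $0\leq t\leq1$ and $|y|$ near $1$. The first term
is a minimal immersion, so the rescaled surface has mean curvature $r^2$ times a smooth
function. Thus $\vec H_\varepsilon$ is a smooth function of $(r,t,y)$. It vanishes for
$t=0$, whence $|\vec H_\varepsilon|\leq Ct$ as claimed.

Away from the branch points
$\vec H_\varepsilon/\varepsilon\to(0,\Delta_N\phi+2\phi)$, and by the claim dominated
convergence applies to $\varepsilon^{-2}|\vec H_\varepsilon|^2d\mu$. The area is at most the
Dirichlet energy, which equals
$8\pi-\frac{\varepsilon^2}{2}\int\phi\cdot(\Delta_N\phi+2\phi)\,d\mu_N+O(\varepsilon^4)$.
As $\varepsilon\to0$ and $\tau\to\tau_0$ we obtain
$$
\W(f_\varepsilon)\leq8\pi+\frac{\varepsilon^2}{4}\,Q(\phi_{\tau_0})+o(\varepsilon^2).
$$
The Teichm\"uller class of $f_\varepsilon$ is a continuous function of $\tau$, and this
function converges locally uniformly to the identity. By Brouwer's theorem it takes
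the value $\tau_0$ at points $\tau_\varepsilon\to\tau_0$. The lemma follows.
\end{proof}

\section{Instability of the double covers}
Let $\wp,\zeta$ be the Weierstra{\ss} functions of $\Lambda=\Z+\tau\Z$. We work on
$\Sigma=\C/2\Lambda$, which has class $\tau$. Put $\omega_1=\frac12$,
$\omega_2=\frac{1+\tau}2$, $\omega_3=\frac\tau2$ and, for $\{j,k,l\}=\{1,2,3\}$,
$$
e_j=\wp(\omega_j),\qquad D_j=(e_j-e_k)(e_j-e_l),\qquad T_jx=e_j+\frac{D_j}{x-e_j}.
$$
The addition formula reads $\wp(z+\omega_j)=T_j\wp(z)$. Hence the $T_j$ are involutions
of the Riemann sphere with $T_jT_k=T_l$. The roots
$g_j=\sqrt{\wp-e_j}=\frac1z-\frac{e_j}2z+\dots$ are odd meromorphic functions on $\Sigma$.
They change only by signs under translations in $\Lambda$, and $g_j'=-g_kg_l$.

Choose $v_j$ with $4D_jv_j^2=1$ and let $V=(v_1g_1,v_2g_2,v_3g_3)$. Lagrange
interpolation at the points $e_j$ gives $V\cdot V=0$ and $V'\cdot V'=\frac14$. Define
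$$
N=-2\Big(V'-\frac{V'\cdot\overline V}{|V|^2}\,V\Big).
$$
Then $N\cdot V=N\cdot\overline V=0$ and $N\cdot N=1$, so $N$ is a real unit vector. Moreover
$$
N_{\bar z}=2\big(\log|V|^2\big)_{z\bar z}\,V=\frac{V}{2|V|^2},\qquad
\Delta_N=8|V|^2\partial_z\partial_{\bar z}.
$$
Thus $N:\Sigma\to\Ss^2$ is conformal with four simple branch points, at $\Lambda/2\Lambda$.
It is therefore a double cover. Expanding at $z=0$ we find
$$
N_j(0)=2v_j(e_j-I),\qquad\mbox{where }I=\frac{\sum|v_j|^2e_j}{\sum|v_j|^2}.
$$
Finally let $p=\pi/b$ and $s=\zeta(z+1)-\zeta(z)-p$. By Legendre's relation the odd
function $Z(z)=\zeta(z)-sz-p\bar z$ is $\Lambda$-periodic. We set
$$
\Dd=\{x\in\C:|x+s|\leq p\}.
$$

\subsection{Second Variation}
For $\alpha\in\C$ and $j=1,2,3$ define
$$
\phi_{j,\alpha}=\Re\frac{\alpha}{4V_j}-\frac12N_jh,\qquad\mbox{where }
h(z)=-\Re\big(\alpha Z(z+\omega_j)\big).
$$

\begin{lem}\label{lemfields}
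The function $\phi=\phi_{j,\alpha}$ is smooth on $\Sigma$, and changes only by signs under
translations in $\Lambda$. With $\beta=(e_j+s)\alpha+p\bar\alpha$ we have
$\phi=\Re(cz)+O(|z|^3)$ and
$$
c=v_j\big(D_j\alpha-(e_j-I)\beta\big),\qquad Q(\phi)=16\pi\Re(v_j\beta c).
$$
The real linear map $\alpha\mapsto c$ is an isomorphism.
\end{lem}

\begin{proof}
Away from its poles $h$ is harmonic, and $2h_z=\alpha/(4V_j^2)+\beta$ by the addition
formula. Since $\Delta_NN=-2N$, we get $(\Delta_N+2)(N_jh)=8\Re(V_jh_z)$ and hence
\begin{equation}\label{eqjacobi}
(\Delta_N+2)\phi=-2\Re(\beta V_j).
\end{equation}
At a zero of $V_j$ we have $V_k'=V_l'=0$, so $V_j'=\pm\frac12$ and $N_j=-2V_j'$.
The poles of the two terms of $\phi$ therefore cancel. Thus $\phi$ is bounded there, and
smooth by (\ref{eqjacobi}). At all other points smoothness is clear. The function $\phi$ is
odd and transforms like $g_j$ under $\Lambda$, and
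$2\phi_z(0)=\alpha/(4v_j)-\frac12N_j(0)\beta=c$. Using $\partial_{\bar z}\frac1z=\pi\delta_0$
at the four poles of $V_j$, we compute
$$
Q(\phi)=-8\Re\Big(\beta\int_\Sigma\phi_{z\bar z}V_j\,dx\,dy\Big)=16\pi\Re(v_j\beta c).
$$

Suppose that $c=0$. Then $\phi=O(|z|^3)$ at the branch points, so Bochner's formula
holds without boundary terms. It gives $2\int|(\nabla^2\phi)^\circ|^2d\mu_N=Q(\phi)=0$.
The divergence of the tracefree Hessian is $\frac12d(\Delta_N\phi+2\phi)$, so
(\ref{eqjacobi}) forces $\beta=0$. The formula for $c$ now yields $\alpha=0$.
\end{proof}

When $\alpha$ runs through the unit circle, $x=-s-p\alpha^{-2}$ runs through $\partial\Dd$.
In terms of this point,
\begin{equation}\label{eqparam}
\beta=(e_j-x)\alpha,\qquad c=v_j\,\alpha\,\ell_j(x),
\end{equation}
where $\ell_j(x)=D_j-(e_j-I)(e_j-x)=(e_j-x)(I-T_jx)$.

\begin{lem}\label{lemmultiplier}
Let $(\mu,\nu)\in\C\times\R$ be nonzero, and put $X=I-\nu/\mu\in\C\cup\{\infty\}$.
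If $\nu\,Q(\phi_{j,\alpha})-16\pi\Re(\mu c^2)\geq0$ for all $\alpha$, then $T_jX\in\Dd$.
\end{lem}

\begin{proof}
By Lemma \ref{lemfields}, $\ell_j$ has no zero on $\partial\Dd$, whatever the value of
$\tau$. Its number of zeros in $\Dd$ is thus independent of $\tau$. For $\tau=i$ we have
$p=\pi$, $s=e_2=I=0$ and $e_1=-e_3=6.87\ldots>\pi$. In this case $\ell_2$ is constant and
$\ell_j(x)=e_j(e_j+x)$ for $j=1,3$. So $\ell_j$ never vanishes in $\Dd$.

By (\ref{eqparam}), the assumption says that
$$
\Re\frac{-p\,v_j^2\,\ell_j(x)\,k_j(x)}{x+s}\geq0\ \mbox{ on }\partial\Dd,\qquad
k_j(x)=\nu(e_j-x)-\mu\ell_j(x).
$$
The affine function $k_j$ can vanish only at $T_jX$. If it had no zero in $\Dd$, the
fraction would have winding number $-1$ and would take a negative value.
\end{proof}

\subsection{Constraint at the Branch Points}
Put $q=e^{i\pi\tau}$, $E_j=(e_j+s+p)/\pi^2$ and $\kappa=E_2+E_3-E_2E_3/E_1$.

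\begin{lem}\label{lemdisks}
Let $b\geq\sqrt3/2$. There is no $X$ with $T_1X,T_2X,T_3X\in\Dd$. If $\Re\kappa<0$, there is
no $X$ with $T_2X,T_3X\in\Dd$. Moreover $\kappa=32q^2+O(|q|^4)$ as $b\to\infty$.
\end{lem}

\begin{proof}
Use the coordinate $y=(x+s+p)/\pi^2$. Then $\Dd$ is given by
$\Re y\geq\frac{\pi b}2|y|^2$, where $\frac{\pi b}{2}\geq1.36$. The $T_j$ keep their form,
with $E_j$ in place of $e_j$. The classical series
$\wp(z)+s+p=\pi^2\sum_{n\in\Z}\sin^{-2}\pi(z+n\tau)$ yields $E_2=m+d$ and $E_3=m-d$, where
$$
m=-8\sum_{l\ {\rm even}}\frac{lq^l}{1-q^{2l}},\quad
d=8\sum_{l\ {\rm odd}}\frac{lq^l}{1-q^{2l}},\quad
E_1=1+8\sum_{l}\frac{q^{2l}}{(1+q^{2l})^2},
$$
all sums being over $l\geq1$. This gives the expansion of $\kappa$. Since
$r=|q|<\frac1{15}$, comparison with geometric series shows
$$
|E_1|\geq0.96,\qquad|m|\leq17r^2,\qquad7.8r\leq|d|\leq8.2r,\qquad|\kappa|\leq106r^2 .
$$

Suppose that $y=T_3X$ and $y'=T_2X$ lie in $\Dd$. The relation $y'=T_1y$ means
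$y+y'=\kappa+yy'/E_1$. For $S=|y|^2+|y'|^2$ we infer $1.36\,S\leq\Re\kappa+0.53\,S$.
Hence $\Re\kappa\geq0$ and $S\leq128r^2$.

Suppose that also $y''=T_1X$ lies in $\Dd$, so $|y''|\leq0.74$. Clearing denominators in
$y''=T_2y$ and $y''=T_3y'$ and subtracting, we find
$$
d\,(2y''-4E_1)=(y-y')(y''-m)-d\,(y+y').
$$
The left side has modulus at least $7.8r\,(3.84-1.48)>18r$. By the Cauchy--Schwarz
inequality, the right side has modulus at most
$(|y''-m|^2+|d|^2)^{1/2}(2S)^{1/2}\leq16r$. This is a contradiction.
\end{proof}

\begin{thm}\label{thmupper}
We have $\M_5(\tau)<8\pi$ for every $\tau$. If $b\geq\sqrt3/2$ and $\Re\kappa<0$, then
$\M_4(\tau)<8\pi$. In particular this holds for $a$ in a compact subset of
$(\frac14,\frac12]$ and $b$ large.
\end{thm}

\begin{proof}
We may assume $b\geq\sqrt3/2$. The pairs $(c^2,Q(\phi_{j,\alpha}))$ form a cone in
$\C\times\R$. By Lemmas \ref{lemmultiplier} and \ref{lemdisks} it lies in no closed
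half-space, so its convex hull is $\C\times\R$. By Carath\'eodory's theorem for cones,
$(0,-1)$ is a sum of three such pairs. The corresponding functions are the components of
a field $\phi:\Sigma\to\R^3$ with $Q(\phi)=-1$ and $c\cdot c=0$ at $z=0$. We have $c\neq0$
because $Q(\phi)\neq0$. At the other branch points the components of $c$ change only by
signs. Thus $\phi$ is admissible.

By Lemma \ref{lemfields} we can continue $\phi$ to nearby $\tau$, keeping $c$ fixed. The
family is continuous in $C^\infty$, by its formula and by (\ref{eqjacobi}). Now Lemma
\ref{lemperturb} gives $\M_5(\tau)<8\pi$.

If $\Re\kappa<0$, the same argument writes $(0,-1)$ as a sum of pairs with $j\in\{2,3\}$.
As a function of $\sigma=c^2$, the form $Q(\phi_{j,\alpha})$ equals
$A_j|\sigma|+\Re(B_j\sigma)$ for some $A_j\in\R$, $B_j\in\C$. If some $A_j<0$, we take two
components with this $j$ and $\sigma=\pm1$. Otherwise both functions are subadditive, and
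components with the same $j$ can be merged without increasing $Q$. In either case there is
an admissible field with values in $\R^2$ and $Q<0$, and Lemma \ref{lemperturb} applies.
\end{proof}

\section{Long tori in $\R^3$ and $\R^4$}
The notation of this section is independent of Section 2, except for $q=e^{i\pi\tau}$.
Let $n\in\{3,4\}$. We study conformal immersions $f_k:\Sigma_{\tau_k}\to\R^n$ with
\begin{equation}\label{eqsequence}
\W(f_k)\leq8\pi,\qquad a_k\to a\in\big(0,\tfrac12\big],\qquad L=\pi b_k\to\infty .
\end{equation}
We mostly omit the index $k$ and pass to subsequences without comment. Constants $C$ do not
depend on $k$, and $X\asymp Y$ means $X/C\leq Y\leq CX$.

Write the torus as $\C^\ast/(\zeta\sim q^2\zeta)$, with $\zeta=e^{t+i\theta}$ and
$q^2=e^{-2L+2\pi ia_k}$. The operators $\nabla$, $\Delta$ and
$D=\frac12(\partial_t-i\partial_\theta)$ refer to the flat cylinder. We put
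$$
Z_t=[t-1,t+1]\times\Ss^1,\quad m(t)=\|\nabla f\|_{L^2(Z_t)},\quad
\Phi=2Df,\quad\omega=\frac{|\Delta f|}{|\nabla f|}.
$$
Then $\Phi\cdot\Phi=\Phi\cdot\Delta f=0$ and $|\vec H|^2d\mu=2\omega^2\,dt\,d\theta$.

We have $\|\Delta f\|_{L^{8/5}}\leq\|\omega\|_{L^2}\|\nabla f\|_{L^8}$ and
$W^{2,8/5}\subset W^{1,8}$. Where $\|\omega\|_{L^2}$ is small, cutting off and absorbing
thus gives an interior bound for $\|\nabla f\|_{L^8}$ in terms of $\|\nabla f\|_{L^2}$.
If $\|\omega\|_{L^2}\to0$ and $\nabla f$ is bounded in $L^2$, it follows that a subsequence
converges in $W^{2,8/5}_{loc}$, up to additive constants, to a weakly conformal harmonic map.

Let $\iota(x)=x/|x|^2$ and $\tilde f=\iota\circ f$. After M\"obius transformations we allow
the value $\infty$, and $\W$ then means the energy in $\Ss^n$. We have
\begin{equation}\label{eqinversion}
|\vec H_{\tilde f}|^2d\tilde\mu=\Big|\vec H+\frac{4f^\perp}{|f|^2}\Big|^2d\mu
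=|\vec H|^2d\mu+8\Delta\log|f|\,dt\,d\theta .
\end{equation}
Let $\Sigma_1=[t_-,t_+]\times\Ss^1$ have complement $\Sigma_2$ in the torus, and let
$f\neq0,\infty$ on $\partial\Sigma_1$. Integrating (\ref{eqinversion}) gives a form of the
identity behind the Li--Yau inequality:
\begin{equation}\label{eqliyau}
\W(f)=\frac{\delta^2}4+2\int_{\partial\Sigma_1}\partial_\nu\log|f|\,d\theta+4\pi j,\qquad
\delta^2=\int_{\Sigma_1}|\vec H|^2d\mu+\int_{\Sigma_2}|\vec H_{\tilde f}|^2d\tilde\mu .
\end{equation}
Here $j$ counts the poles of $f$ in $\Sigma_1$ and its zeros in $\Sigma_2$.

\subsection{Normal Form}
\begin{dfi}
A sequence $t_k$ is flat of order $l\in\Z\setminus\{0\}$ for $f$ if every subsequence of
$f(t_k+\cdot)/m(t_k)$ subconverges in $W^{1,8}_{loc}(\R\times\Ss^1)$ to $\Re(e\zeta^l)$, for
some null vector $e$. It is a neck if
$$
\frac{f(t_k+\cdot)-p}{m(t_k)}\to\Re(\xi_+\zeta+\xi_-\zeta^{-1})+ct
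\quad\mbox{in }W^{1,8}_{loc},\quad\mbox{with }\xi_\pm\neq0 .
$$
The point $p$, called the center, is the mean of $f$ over the circle $t=t_k$.
\end{dfi}

For a unit null vector $e$ and $z\in\C^\ast$ we have
\begin{equation}\label{eqplane}
\iota(\Re(ez))=2\Re(\bar e/z).
\end{equation}
So a flat sequence of order $l$ for $f$ is flat of order $-l$ for $\tilde f$.

\begin{lem}\label{lemneck}
Let $t_\pm$ be flat of orders $l_-<0<l_+$, with $t_-<t_+<t_-+2L$. Then $l_\pm=\pm1$, and
in (\ref{eqliyau}) we have $j=0$ and $\delta\to0$. There is a neck $t_0\in(t_-,t_+)$, with
center $p$, such that every sequence $t\in[t_-,t_+]$ with $t-t_0\to\pm\infty$ is flat of
order $\pm1$ for $f-p$.
\end{lem}

\begin{proof}
By averaging, we can move the two circles by at most $1$ so that the boundary term in
(\ref{eqliyau}) is at least $4\pi(l_+-l_-)-o(1)$. The same holds after any bounded shift of
the circles. As $\W(f)\leq8\pi$, the first assertions follow, and $\omega\to0$ in $L^2$ on
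every bounded enlargement of $\Sigma_1$.

Next we use a three-annulus argument in the manner of \cite{Si}. Put
$r(t)=\log(m(t+1)/m(t))$ and fix $\kappa\in\R\setminus\Z$. For large $k$, and $t$ within a
fixed distance of $[t_-,t_+]$, we claim
\begin{equation}\label{eqthree}
r(t-1)\geq\kappa\quad\Longrightarrow\quad r(t)>\kappa .
\end{equation}
Otherwise we translate and scale to get a holomorphic limit $\Phi$ with $m(0)=1$ and
$m(\pm1)\leq e^{\pm\kappa}$. For this limit $m(t)^2=\sum_lC_le^{2lt}$ with $C_l\geq0$. Equality
in $m(0)^2\leq m(-1)m(1)$ leaves a single term, with $l=\kappa$, which is impossible.

Since $r\to\pm1$ near $t_\pm$, (\ref{eqthree}) implies $|r|\leq1+o(1)$ throughout. Along any
sequence in $[t_-,t_+]$, the rescaled $\Phi$ therefore subconverges to some
$\xi_+\zeta+c-\xi_-\zeta^{-1}$. Here $c$ is real because $\partial_\theta f$ has mean zero, and
$|c|^2=2\xi_+\cdot\xi_-$ by conformality.

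Let $t_0$ minimize $m$ on $[t_-,t_+]$, so that $t_\pm-t_0\to\pm\infty$. If one of $\xi_\pm$
vanished for the limit at $t_0$, then $c=0$ and the limiting $m$ would have no minimum. So
$t_0$ is a neck, and the limiting $r$ tends to $\pm1$ at $\pm\infty$. By (\ref{eqthree}), for each
$\kappa\in(0,1)$ there is $R$ such that $r>\kappa$ on $[t_0+R,t_+]$ and $r<-\kappa$ on
$[t_-,t_0-R]$ for large $k$. Hence limits of $\Phi$ along $t-t_0\to\pm\infty$ are multiples of
$\zeta^{\pm1}$. Summing a geometric series gives $|f-p|\leq Cm(t)$ on $Z_t$, so the limits of
$f-p$ have no constant term.
\end{proof}

\begin{lem}\label{lemnormal}
After M\"obius transformations and translations in $t$, there is $t_1=L+o(L)$ such that:
\begin{itemize}
\item[(a)] $0$ is a neck for $f$ with $m(0)=1$, and $t_1$ is a neck for $\tilde f$. Both have center $0$.
\item[(b)] A sequence in $(0,t_1)$, respectively in $(t_1-2L,0)$, whose distance from both
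endpoints tends to infinity is flat for $f$ of order $1$, respectively $-1$.
\end{itemize}
\end{lem}

\begin{proof}
We first find two flat sequences, compare \cite[Section 5]{KL}. Let $e^{2\gamma}$ be the
conformal factor and $\bar\gamma(t)$ the mean of $\gamma$ over the circle. The second
fundamental form satisfies $\int|A|^2d\mu=4\W(f)\leq32\pi$, so $\Delta\gamma$ is bounded in
$L^1$. The Green function of the flat torus has gradient at most $C(1+1/{\rm dist})$. Hence
$\|\nabla\gamma\|_{L^1(Z_t)}\leq C$ for all $t$. Normalize so that
$\min\bar\gamma=\bar\gamma(0)=0$.

On a disk with $\int|A|^2d\mu\leq2\pi$, the estimate of M\"uller and \v{S}ver\'ak bounds
$\gamma$ in $L^\infty\cap W^{1,2}$ on the half-size disk in terms of its $L^1$ norm; see
\cite{MS} and \cite[Section 2]{KL}. The measures $|A|^2d\mu$ converge to a finite measure on
the cylinder. After a translation, $f$ is thus locally bounded away from finitely many points.

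Choose $R_k\to\infty$ so slowly that $\int_{Z_t}|A|^2d\mu\to0$ whenever $|t|\to\infty$ and
$|t|\leq2R_k$. Along such a sequence with $|t|\leq R_k$, the same estimate shows that
$e^{-\bar\gamma(t)}\Phi$ subconverges in $L^8_{loc}$ to $Fe$. Here $e$ is a constant null
vector, and $F$ is holomorphic without zeros. The harmonic function $\log|F|$ has bounded
gradient, so $F$ is a multiple of some $\zeta^l$. We have $l\neq0$ since $\partial_\theta f$ has
mean zero.

Consequently, for some $R$ and large $k$, the continuous function
$\bar\gamma(t+1)-\bar\gamma(t)$ stays within $\frac14$ of a nonzero integer $l_+$ on $[R,R_k]$,
and of a nonzero integer $l_-$ on $[-R_k,-R]$. From $\bar\gamma\geq0$ we get $l_-<0<l_+$. On
these intervals $|f|\leq Ce^{\bar\gamma}$, so $\pm R_k$ is flat of order $l_\pm$.

Apply Lemma \ref{lemneck} to $f$, and normalize to $t_0=0$, $p=0$, $m(0)=1$. Then apply it to
$\tilde f$ on $[t_+,t_-+2L]$. We get a neck $t_1$ for $\tilde f$, with center $\tilde p$ and
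scale $\tilde m=\|\nabla\tilde f\|_{L^2(Z_{t_1})}$. Both tend to zero, because $t_+$ is flat for
$\tilde f$ and for $\tilde f-\tilde p$, at a scale tending to zero. For $|y|,|y'|\leq1$ let
$$
f^\ast=\iota(\tilde f-\tilde p-\tilde my')-y .
$$
Using $\iota(\iota(x)-y)=x+O(|x|^2|y|)$, we have, uniformly in $y,y'$,
$$
f^\ast=f-y+o(1)\ \mbox{ near }t=0,\qquad
\frac{\iota\circ f^\ast}{\tilde m}=\frac{\tilde f-\tilde p}{\tilde m}-y'+o(1)\ \mbox{ near }t=t_1 .
$$
By Brouwer's theorem there are $y,y'\to0$ for which both circle means vanish. Replacing $f$ by
$f^\ast$ and rescaling gives (a).

If $R_k\to\infty$ slowly, then (a) implies that $t_1-R_k$ and $t_1+R_k-2L$ are flat for $f$ of
orders $1$ and $-1$. The neck which Lemma \ref{lemneck} finds between them stays at bounded
distance from $0$, so its center is bounded. This proves (b). Between these two circles we
then have $\log m(t)=|t|+o(L)$. On both circles $|f|\asymp m$ and
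$\log|f|=-\log\tilde m+o(L)$. Hence $t_1=2L-t_1+o(L)$.
\end{proof}

By (a) and (b), for $|t'|\leq3L/4$ and $t$ between $0$ and $t'$,
\begin{equation}\label{eqgrowth}
m(t)=e^{|t|+o(L)},\qquad m(t)\leq Ce^{-|t'-t|/2}m(t'),\qquad
\|\nabla f\|_{L^8(Z_t)}\leq Cm(t).
\end{equation}

From now on $\Sigma_1=[-T_-,T_+]\times\Ss^1$ with $T_\pm=L/2$, and $\delta$ is as in
(\ref{eqliyau}). Near the circle $t=T_+$ we use the coordinate $s=t-T_+$. Let $P_+$ be the
plane spanned by the real and imaginary parts of the first Fourier coefficient of $f$ on this
circle. For a suitable $\rho_+\asymp m(T_+)$ and a suitable isometry $P_+\cong\C$,
$$
f/\rho_+=(w,u)\in\C\times P_+^\perp,\qquad(w,u)\to(e^{s+i\theta},0)\ \mbox{ in }W^{2,8/5}_{loc}.
$$
Let $e_+=(1,-i)/\sqrt2\in P_+\otimes\C$. The substitution $\zeta\mapsto1/\zeta$ interchanges the
two circles and preserves invariance under $q^2$. It defines $P_-,\rho_-,e_-$ and $u_-$, and
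each statement about one circle has a counterpart for the other. With $u_+=u$ put
$$
\eta=\delta+\|u_+\|_{W^{1,2}(|s|\leq3)}+\|u_-\|_{W^{1,2}(|s|\leq3)}\to0 .
$$
We have $\eta>0$, since otherwise unique continuation for harmonic functions would make $f$
an unbranched covering of a round sphere.

The second neck is described by $f'(\zeta')=\tilde f(e^{t_1}/\zeta')/\tilde m$, which again has
the properties in Lemma \ref{lemnormal}. We mark its data with a prime, using the same two
circles, the same planes and the same $\eta$. By (\ref{eqplane}) and $f(\zeta)=f(q^2\zeta)$,
\begin{equation}\label{eqprime}
e_+'=\bar e_+,\quad e_-'=e^{2\pi ia_k}\bar e_-,\quad\rho_\pm'=\frac1{\tilde m\rho_\pm},\quad
T_\pm'=\frac L2+o(L),\quad T_+'+T_-'=L .
\end{equation}
Near the first circle $s'+i\theta'=-(s+i\theta)$ and $u'=u/(|w|^2+|u|^2)$. In particular $u'$ is
also $O(\eta)$ in $W^{1,2}(|s|\leq3)$, and the estimates below apply equally to $f'$.

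\begin{lem}\label{lemcircle}
We have $\|\omega\|_{L^2}\leq C\eta$ on $[-T_--3,T_++3]\times\Ss^1$. On $\{|s|\leq2\}$ we have
$\|u\|_{W^{2,8/5}}\leq C\eta$ and $\|\bar Dw\|_{L^2}\leq C\eta^2$. If $u/\eta\to e^sv$ weakly in
$W^{2,8/5}(|s|\leq2)$, then
$$
\frac1{\eta^2}\Big(2\int_{s=0}\partial_s\log|f|\,d\theta-4\pi\Big)\to
B(v):=\int_{s=0}\big(|v_\theta|^2-|v|^2-|v_s|^2\big)\,d\theta .
$$
\end{lem}

\begin{proof}
Scale so that $\rho_+=1$. The angle between the tangent plane and $P_+$ is at most
$C|\nabla u|/|\nabla f|$. Hence $|f^\perp||\nabla f|\leq C(|u||\nabla f|+|f||\nabla u|)$, which is
$O(\eta)$ in $L^2(|s|\leq3)$. The bound for $\omega$ follows from (\ref{eqinversion}). Thus
$\Delta f=O(\eta)$ in $L^{8/5}(|s|\leq3)$, which gives the bound for $u$.

Likewise, on $\{|s|\leq2\}$ the function $w$ differs by $O(\eta)$ in $W^{2,8/5}$ from a harmonic
function converging smoothly to $e^{s+i\theta}$. Recall that $W^{1,8/5}$ embeds into $L^8$ and
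has traces in $L^4$. So the set $G=\{|Dw|<\frac1{10}\}$ has area $O(\eta^8)$ in $\{|s|\leq2\}$,
and length $O(\eta^4)$ in $\{s=0\}$. By H\"older's inequality, the restriction of $\bar Dw$ to $G$
is $O(\eta^3)$, both in $L^2(|s|\leq2)$ and in $L^1(s=0)$. Outside $G$, conformality gives
$$
\bar Dw=-\overline{Du\cdot Du}\,/\,\overline{Dw}.
$$
This proves the bound for $\bar Dw$. Finally, as $w$ has winding number one,
$$
2\int_{s=0}\partial_s\log|f|\,d\theta-4\pi
=\int_{s=0}\Big(4\Re\frac{\bar Dw}{w}+\partial_s\log\Big(1+\frac{|u|^2}{|w|^2}\Big)\Big)d\theta .
$$
The traces of $\nabla u/\eta$ converge strongly in $L^2$. After division by $\eta^2$ the
integral therefore tends to $\int(|U_\theta|^2-|U_s|^2+\partial_s|v|^2)\,d\theta$, where $U=e^sv$.
This equals $B(v)$.
\end{proof}

\subsection{Constraint at the Necks}
We write $X=O^\ast(Y)$ if $|X|\leq e^{o(L)}Y$, uniformly in the variables $t$ and $l$.

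For a compactly supported $F$ on the cylinder, let $\mathcal GF$ be the solution of
$\Delta\psi=F$ whose circle mean vanishes together with its derivative at $t=0$, and whose other
Fourier modes decay at infinity. The Green function for these modes decays like $e^{-|t|}$. With
$\varphi(t)=\|F\|_{L^{8/5}(Z_t)}$, local elliptic estimates thus give
\begin{equation}\label{eqgreen}
\|\mathcal GF\|_{W^{2,8/5}(Z_t)}\leq C\int_\R e^{-|t-t'|}\varphi(t')\,dt'
+C\int_{I_t}(1+|t-t'|)\,\varphi(t')\,dt',
\end{equation}
where $I_t$ is the $1$-neighbourhood of the interval between $0$ and $t$. The same inequality
holds with the norms $W^{1,1}$ and $L^1$.

Let $F=\Delta f$ for $-T_--2<t<T_++2$ and $F=0$ elsewhere, and put $\psi=\mathcal GF$. Then
$\varphi\leq C\eta\,m$, and (\ref{eqgrowth}) yields
\begin{align}
\|\psi\|_{W^{2,8/5}(Z_t)}&=O^\ast(\eta)\,e^{|t|}&&\mbox{for }-T_--1\leq t\leq T_++1,\label{eqpsi1}\\
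\|\psi\|_{W^{2,8/5}(Z_t)}&\leq C\eta\rho_+e^{(t-T_+)/2}&&\mbox{for }0\leq t\leq T_++1.\label{eqpsi2}
\end{align}
The harmonic function $f-\psi$ has no constant term, since the neck has center $0$. So
\begin{equation}\label{eqlaurent}
f=\psi+ct+\Re\sum_{l\neq0}\xi_l\zeta^l,\qquad c\in\R^n,\ \xi_l\in\C^n .
\end{equation}
For a unit vector $e$, let $|x\wedge e|$ denote the distance of $x$ from $\C e$. We put
$$
\vartheta=|e_-\wedge e_+|,\qquad\sigma=e_+\cdot e_-,\qquad\Theta=\vartheta+\eta+|c|,\qquad
\lambda_\pm=\xi_{\pm1}\cdot\bar e_\pm .
$$
Write $e_-=\alpha e_++\sigma\bar e_++e^\perp$ with $e^\perp\in P_+^\perp\otimes\C$. Then
\begin{equation}\label{eqangles}
\vartheta^2=1-|\alpha|^2=|\sigma|^2+|e^\perp|^2,\qquad e^\perp\cdot e^\perp=-2\alpha\sigma,
\end{equation}
and these imply $|\sigma|\leq4\vartheta^2$.

\begin{lem}\label{lemrelations}
We have $\Theta=O^\ast(\vartheta+\eta)$ and, for $l\geq1$,
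\begin{gather}
|\xi_{\pm l}|+\eta^{-1}|\xi_{\pm l}\wedge e_\pm|=O^\ast(1)\,e^{-(l-1)(T_\pm+1)},\label{eqcoeff}\\
|c|^2=2\sigma\big(\lambda_+\lambda_-+O^\ast(e^{-L/2})\big)+O^\ast(\eta\Theta),\label{eqzero}\\
\lambda_\pm\,c\cdot e_\pm=O^\ast\big(e^{-L/2}|\sigma|+\eta\Theta\big).\label{eqone}
\end{gather}
\end{lem}

\begin{proof}
Near $t=T_+$ we have $|\Phi\cdot e_+|=\sqrt2\rho_+|\bar Dw|$ and
$|\Phi\wedge e_+|^2=|\Phi\cdot e_+|^2+4\rho_+^2|Du|^2$. By Lemma \ref{lemcircle}, the $L^2$ norms
on $\{T_\pm\leq\pm t\leq T_\pm+2\}$ satisfy
\begin{equation}\label{eqends}
\|\Phi\|+\eta^{-1}\|\Phi\wedge e_\pm\|+\eta^{-2}\|\Phi\cdot e_\pm\|=O^\ast(1)\,e^{T_\pm}.
\end{equation}
Cauchy's estimates for $\Phi-2D\psi=c+\sum l\xi_l\zeta^l$ now give (\ref{eqcoeff}).

Combining (\ref{eqpsi1}), (\ref{eqcoeff}) and (\ref{eqends}), both functions $|\Phi\wedge e_\pm|$
are $O^\ast(\Theta)e^{|t|}$ in $L^2(Z_t\cap{\rm supp}\,F)$. Since $\Delta f\cdot\Phi=0$, we have
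the pointwise bound
$$
|\Delta f\cdot e_\pm|\leq\omega\,|\Phi\wedge e_\pm| .
$$
The $L^1$ version of (\ref{eqgreen}) therefore yields
$\|D\psi\cdot e_\pm\|_{L^1(Z_t)}=O^\ast(\eta\Theta)e^{|t|}$. Using (\ref{eqends}) and Cauchy's
estimates again, we get $\xi_{\pm l}\cdot e_\pm=O^\ast(\eta\Theta)e^{-(l-1)(T_\pm+1)}$.

Split $\xi_{\pm l}$ into a multiple of $e_\pm$ and a Hermitian orthogonal remainder. The product
of the remainder with $e_\pm$ obeys the last bound. So does its product with $e_\mp$, by
(\ref{eqcoeff}) and because $e_\mp$ has distance $\vartheta$ from $\C e_\pm$. On $Z_0$ we can thus write
$$
\Phi=c+S_+e_++S_-e_-+R,\qquad\|R\|_{L^2}=O^\ast(\eta),\quad\|R\cdot e_\pm\|_{L^1}=O^\ast(\eta\Theta).
$$
Here $S_\pm=\pm\lambda_\pm\zeta^{\pm1}+O^\ast(e^{-L/2})$ is a power series in $\zeta^{\pm1}$ without
constant term. From $\Phi\cdot\Phi=0$ we obtain
$$
|c|^2+2S_+\,c\cdot e_++2S_-\,c\cdot e_-+2\sigma S_+S_-=O^\ast(\eta\Theta)\quad\mbox{in }L^1(Z_0).
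$$
The coefficients of $\zeta^0$ and $\zeta^{\pm1}$ give (\ref{eqzero}) and (\ref{eqone}). Finally
(\ref{eqzero}) implies $|c|^2=O^\ast(\vartheta^2+\eta\Theta)$, whence $\Theta=O^\ast(\vartheta+\eta)$.
\end{proof}

By (\ref{eqprime}) we have $\vartheta'=\vartheta$ and $\sigma'=e^{2\pi ia_k}\bar\sigma$. The next
lemma is where the assumptions $a\notin\Z$ and $n\leq4$ are used.

\begin{lem}\label{lemflux}
Suppose that $\vartheta>\eta e^{L/5}$. Then $n=4$, $|e^\perp|/\vartheta\to1$ and $c=O^\ast(\eta)$.
The numbers $\lambda_\pm$ have positive limits, $\rho_\pm\asymp e^{T_\pm}$, and
$T'_\pm=\frac L2+O(1)$.
\end{lem}

\begin{proof}
Now $\eta<e^{-L/5}$ and $\Theta=O^\ast(\vartheta)$. By (\ref{eqpsi1}), $\psi\to0$ locally, so
$\xi_{\pm1}$ converge to the nonzero coefficients of the neck. Comparing first Fourier
coefficients on the two circles gives $\lambda_\pm=(\sqrt2+o(1))\rho_\pm e^{-T_\pm}$. This proves the
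claims about $\lambda_\pm$ and $\rho_\pm$, and they also hold for $f'$. Since $\rho_+\asymp\rho_-$,
(\ref{eqprime}) yields $\rho'_+\asymp\rho'_-$ and hence $T'_\pm=\frac L2+O(1)$.

Assume that $|\sigma|\geq\eta\vartheta e^{L/10}$ along a subsequence. The left side of
(\ref{eqzero}) is nonnegative, so $\sigma/|\sigma|\to1$. The second neck gives
$\sigma'/|\sigma'|\to1$ in the same way. Then $e^{2\pi ia}=1$, contrary to (\ref{eqsequence}).
We conclude that
$$
|\sigma|\leq\eta\vartheta e^{L/10}\leq\vartheta^2e^{-L/10}.
$$
By (\ref{eqangles}) this implies $|e^\perp|/\vartheta\to1$ and
$e^\perp\cdot e^\perp=o(|e^\perp|^2)$. The latter is impossible if $P_+^\perp$ is a line, so $n=4$.

Equation (\ref{eqone}) now reads $c\cdot e_\pm=O^\ast(\eta\vartheta)$. As $c$ is real, its component
in $P_+$ is $O^\ast(\eta\vartheta)$, and its component $c^\perp$ in $P_+^\perp$ satisfies
$c^\perp\cdot e^\perp=O^\ast(\eta\vartheta)$. Since $P_+^\perp$ is two-dimensional,
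$$
|c^\perp|^2|e^\perp|^2\leq2|c^\perp\cdot e^\perp|^2+|c^\perp|^2|e^\perp\cdot e^\perp| ,
$$
as one sees by taking $c^\perp$ along the first coordinate axis. Thus $c=O^\ast(\eta)$.
\end{proof}

\subsection{Second Variation on the Spheres}
\begin{lem}\label{lemlimit}
The functions $u/\eta$ and $u'/\eta$ subconverge weakly in $W^{2,8/5}_{loc}(\R\times\Ss^1)$ to
$e^sv$ and $e^{-s}v$, where
\begin{equation}\label{eqasymptotics}
\begin{aligned}
v&=\Re(\beta e^{-2s-i\theta})+O(e^{|s|/2})&&\mbox{as }s\to-\infty,\\
v&=\Re(\beta'e^{2s+i\theta})+O(e^{|s|/2})&&\mbox{as }s\to+\infty .
\end{aligned}
\end{equation}
Either $\beta=\beta'=0$, or $n=4$ and $\beta\cdot\beta'=e^{2\pi ia}|\beta||\beta'|\neq0$.
\end{lem}

\begin{proof}
We may assume that either $\vartheta\leq\eta e^{L/5}$ for all $k$, or Lemma \ref{lemflux} applies.
In both cases $c=O^\ast(\eta e^{L/5})$.

Project (\ref{eqlaurent}) to $P_+^\perp$ and divide by $\eta\rho_+$. By (\ref{eqpsi2}), $\psi$
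contributes $O(e^{s/2})$ for $s\leq0$. Lemma \ref{lemcircle}, (\ref{eqpsi2}) and Cauchy's estimates
on $\{|s|\leq2\}$ give
$$
|\xi_l^\perp|\,e^{l(T_++1)}\leq C\eta\rho_+\quad(l\geq1),\qquad
|\xi_{-1}^\perp|\,e^{-T_+}\leq C\eta\rho_+ .
$$
So the terms with $l\geq1$ contribute $O(e^s)$ for $s\leq0$, and we can define
$$
\beta=\lim\frac{\xi_{-1}^\perp e^{-T_+}}{\eta\rho_+},\qquad\mbox{where }
\xi_{-1}^\perp=\lambda_-e^\perp+O^\ast(\eta).
$$
In the case of Lemma \ref{lemflux}, the bound for $\xi_{-1}^\perp$ shows
$\vartheta=O^\ast(\eta e^L)$. In the other case this is trivial. Hence
$\xi^\perp_{-l}=O^\ast(\eta e^L)e^{-(l-1)T_-}$ by (\ref{eqcoeff}). As $\rho_+=e^{L/2+o(L)}$, the
terms $\xi_{-l}\zeta^{-l}$ with $l\geq2$ and the term $ct$ contribute $o(1)$, locally smoothly in
$(s,\theta)$. This proves the convergence of $u/\eta$ on $\{s<2\}$ and the first expansion.

The same argument for $f'$ treats $u'/\eta$ on $\{s>-2\}$ and gives the second expansion. The
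relation $u=(|w|^2+|u|^2)u'$ extends both limits to the whole cylinder.

If $\vartheta\leq\eta e^{L/5}$, then $\beta=\beta'=0$. Otherwise Lemma \ref{lemflux} and
(\ref{eqprime}) show that $\beta$ and $\beta'$ are positive multiples of $x$ and $e^{2\pi ia}\bar x$,
where $x=\lim e^{-L}e^\perp/\eta$.
\end{proof}

\begin{lem}\label{lemform}
Let $v\in W^{2,8/5}_{loc}(\R\times\Ss^1,\R^n)$ satisfy (\ref{eqasymptotics}), and assume that
$$
J(v)=\frac14\int_{s<0}|\Delta v+2v_s+v|^2+\frac14\int_{s>0}|\Delta v-2v_s+v|^2+B(v)
$$
is finite. Then $J(v)\geq8\pi\Re(\beta\cdot\beta')$. If $\beta=\beta'=0$ and $J(v)=0$, then
$v=\Re(ye^{-i\theta})$ for a constant vector $y$.
\end{lem}

\begin{proof}
The form $J$ is the sum of its values on the Fourier modes $\Re(y(s)e^{-il\theta})$, $l\geq0$,
and each $y$ is of class $C^1$.

Let $l\neq1$. On $s<0$ we have $y''+2y'+(1-l^2)y\in L^2$ and $y=O(e^{|s|/2})$. The characteristic
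roots $-1\pm l$ are nonzero integers, so $y\in W^{2,2}(-\infty,0)$. Similarly
$y\in W^{2,2}(0,\infty)$. After expanding the squares, the mixed terms cancel the boundary term.
The mode thus contributes a positive multiple of
$$
\int_\R\Big(\frac14|y''+(1-l^2)y|^2+|y'|^2\Big)ds ,
$$
which is positive unless $y=0$.

For $l=1$ put $z_-=y'+2\beta e^{-2s}$ on $s<0$, and $z_+=y'-2\bar\beta'e^{2s}$ on $s>0$. Then
$z_\pm'\mp2z_\pm\in L^2$, and (\ref{eqasymptotics}) excludes the growing homogeneous solutions. So
$z_\pm\in W^{1,2}$, and
$$
\frac14\int|z_\pm'\mp2z_\pm|^2=|z_\pm(0)|^2+\frac14\int|z_\pm'\pm2z_\pm|^2 .
$$
With $z=y'(0)$, this mode contributes at least
$$
\pi\big(|z+2\beta|^2+|z-2\bar\beta'|^2-|z|^2\big)
=\pi|z+2\beta-2\bar\beta'|^2+8\pi\Re(\beta\cdot\beta').
$$
If $\beta=\beta'=0$ and the contribution vanishes, then $z_\pm(0)=0$ and $z_\pm'\pm2z_\pm=0$. Hence
$y$ is constant.
\end{proof}

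\begin{thm}\label{thmlower}
Let $K$ be a compact subset of $(0,\frac12]$ if $n=3$, and of $(0,\frac14)$ if $n=4$. There is
$b_0$ such that for $a\in K$ and $b\geq b_0$, every conformal immersion
$f:\Sigma_{a+ib}\to\R^n$ has $\W(f)>8\pi$.
\end{thm}

\begin{proof}
Otherwise there is a sequence as in (\ref{eqsequence}) with $a\in K$. Let $v_\pm$ be the limits
of Lemma \ref{lemlimit} at the two circles, and let $\delta_\infty=\lim\delta/\eta$. From
(\ref{eqliyau}) and Lemma \ref{lemcircle} we get
\begin{equation}\label{eqfinal}
\frac{\delta_\infty^2}4+B(v_+)+B(v_-)=\lim\frac{\W(f)-8\pi}{\eta^2}\leq0 .
\end{equation}
On $\{s<0\}$ we have $|\vec H|^2d\mu\geq2|\Delta u|^2|\nabla(w,u)|^{-2}ds\,d\theta$, where
$|\nabla(w,u)|\to\sqrt2e^s$ in $L^2_{loc}$. Also $e^{-s}\Delta(e^sv)=\Delta v+2v_s+v$. The analogous
statements hold for $\tilde f$ and $u'$ on $\{s>0\}$. By weak lower semicontinuity,
(\ref{eqfinal}) therefore implies $J(v_+)+J(v_-)\leq0$.

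For $n=4$ we have $\cos2\pi a>0$. So in either dimension, Lemmas \ref{lemlimit} and \ref{lemform}
force $\beta=\beta'=0$ at both circles, and $J(v_\pm)=0$. By the choice of $P_\pm$, the first
Fourier mode of $v_\pm$ vanishes on $s=0$. Lemma \ref{lemform} thus gives $v_\pm=0$, and
(\ref{eqfinal}) gives $\delta_\infty=0$. Since $u_\pm/\eta$ converges strongly in $W^{1,2}_{loc}$,
all three terms in the definition of $\eta$ are $o(\eta)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequalities $\M_n(\tau)<8\pi$ in (i) and (ii) follow from Theorem \ref{thmupper}, and the
minimizers exist by the results quoted after (\ref{bound}). The rest of (ii) follows from Theorem
\ref{thmlower} and the inequality $\M_4(\tau)\leq8\pi$ of \cite{LS}. In (iii), if
$\M_3(\tau)\leq8\pi$, then the infimum would be attained by \cite{LS}, contradicting Theorem
\ref{thmlower}.
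\end{proof}

\end{document}
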